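\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\tl}{\mathrm{tl}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\bg}{\mathrm{big}}

\begin{document}

\centerline{\Large\bf Factor 2 approximation and hardness}
\centerline{\Large\bf for embedding graph metrics into trees}

\vspace{7mm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{footnotesize}\noindent{\bf Abstract.}
We give a polynomial factor 2 algorithm for the optimal multiplicative distortion of embedding an unweighted graph into a tree metric. This improves the factor 6 of Chepoi, Dragan, Newman, Rabinovich, and Vax\`es. We also show that every factor below $3/2$ is NP-hard. For the additive distortion of arbitrary finite metrics, the same method gives the factor $2+\eps$ in polynomial time and the factor $3/2+\eps$ in quasi-polynomial time. The constant $3/2$ is optimal for this problem unless NP has quasi-polynomial algorithms. The previous bounds for it, 3 and $9/8$, are due to Agarwala, Bafna, Farach, Paterson, and Thorup.
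\end{footnotesize}

\section{Introduction}

\subsection{Avant-propos}

How well can a given metric be represented by a tree, and can a nearly best tree be found efficiently? This question arose in phylogeny and has returned in network design and in coarse graph theory. The answer depends on how the error is measured.

For the {\em additive} error, Agarwala et al.~\cite{ABFPT} (see also \cite{CF}) showed that the tree metric closest to a distance matrix in the $\ell_\infty$-norm can be approximated within a factor 3, and that factors below $9/8$ are NP-hard. We know of no later improvement of either constant.

For the {\em multiplicative} distortion, constant factors are known when the input is the metric of an unweighted graph. The first one, about 100, was obtained in \cite{BIS} and lowered to 27 in \cite{BDHSZ}. Chepoi, Dragan, Newman, Rabinovich, and Vax\`es \cite{CDNRV} reached the factor 6 by means of layering partitions. Dragan's recent overview \cite{Dr} lists 6 as the best known factor, and an unspecified small constant as the known hardness. For the related parameter {\em tree-length}, the known factor is 3 \cite{DG}, and Lokshtanov \cite{Lo} proved that factors below $3/2$ are NP-hard in weighted graphs. The outerplanar part of \cite{CDNRV} has been extended to $K_{2,t}$-minor free hosts \cite{ADG,CV}; here we consider only trees.

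The algorithms of \cite{ABFPT,CDNRV} and the factor 3 algorithm of \cite{DG} choose a root $s$ and give each point $v$ the height $d(s,v)$. This approach yields a little more than is stated in \cite{CDNRV}. For a graph of optimal distortion $\lambda^*$, that paper constructs a tree $H'$ with $d_{H'}\le d\le d_{H'}+D$, where $D\le 3\lambda^*$. Hanging each vertex on a new edge of length $D/2$ gives distortion at most $3\lambda^*+1$. Thus the real benchmark for all three problems is the factor 3.

\subsection{Our results}

We treat the heights as unknowns. The conditions which they must satisfy are not monotone, but they become monotone if we write the height function as the average of an unknown function and a fixed one, called the {\em anchor}. The resulting system is solved by a simple iteration.

Our main result (Theorem \ref{mult}) is a polynomial algorithm which embeds a graph into a tree with distortion at most $2\lambda^*-1+\eps$, and hence a factor 2 approximation. For additive distortion, the same system gives the factor $2+\eps$. A better anchor can be found in a list of quasi-polynomial size, and it gives the factor $3/2+\eps$ (Theorem \ref{add}). A single reduction shows that, in unweighted graphs, it is NP-hard to approximate the multiplicative distortion, the additive distortion, or the tree-length within any factor below $3/2$ (Theorem \ref{hard}). We also obtain a factor 2 algorithm for tree-length (Proposition \ref{treelength}).

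These results determine the threshold of approximability of additive distortion in quasi-polynomial time. For multiplicative distortion they place it between $3/2$ and 2, and we have not closed this gap.

\subsection{Preliminaries}

Graphs are finite, connected, and unweighted. We write $d$ for the input metric and $n\ge 2$ for the number of its points. Host trees have nonnegative edge lengths and may contain Steiner points. Their edges are viewed as segments, and $P_T(u,v)$ is the path between two points $u,v$ of a tree $T$. As in \cite{CDNRV}, embeddings are non-contracting. Thus $\lambda^*$ is the least $\lambda$ such that $d\le d_T\le\lambda d$ for some tree $T$, and $\delta^*$ is the least $\delta$ such that $d\le d_T\le d+\delta$ for some tree $T$. For a graph, the inequality $d_T\le\lambda d$ needs to be checked only on edges, and a star shows that $\lambda^*<n$.

A {\em tree-decomposition} of a graph $G=(V,E)$ is a tree with a {\em bag} $X_t\subseteq V$ at each node $t$, such that both ends of each edge lie in a common bag and the nodes whose bags contain a vertex $x$ form a subtree $T_x$. Its {\em length} is the largest diameter in $G$ of a bag. The {\em tree-length} $\tl(G)$ is the least length of a tree-decomposition. We have
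\begin{equation}\label{chain}
\tl(G)\le\lambda^*(G)\le\delta^*(G)+1 .
\end{equation}
For the first inequality, subdivide an optimal host $T$ at the midpoints of the paths $P_T(x,y)$, $xy\in E$, and take $X_t=\{x:d_T(x,t)\le\lambda^*/2\}$. Running times count arithmetic operations.

\section{Preliminary results}\label{prelim}

In this section, $d$ is any symmetric real function on pairs of points of an $n$-set $X$, with $d(u,u)=0$. We are also given a connected graph on $X$, whose edges are called {\em links}, and a number $U(xy)$ for each link $xy$. We look for a tree $T$ such that
\begin{equation}\label{goal}
d_T(u,v)\ge d(u,v)\ \text{ for all }u,v,\qquad d_T(x,y)\le U(xy)\ \text{ for all links }xy .
\end{equation}
A {\em walk} follows links, uses at least one link, and may be closed.

\subsection{Heights and trees}

For $h:X\to\mathbb R$ and $u,v\in X$, possibly equal, set
$$\mu_h(u,v)=\max_W\ \min_{xy\in W}\big(h(x)+h(y)-U(xy)\big),$$
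where $W$ ranges over the walks from $u$ to $v$. All these numbers can be read off a maximum spanning tree in $O(n^2)$ time. The next lemma is a form of the classical passage between tree metrics and ultrametrics used in \cite{ABFPT,CF,FKW}.

\begin{lemma}\label{heights}
If $h(u)+h(v)-\mu_h(u,v)\ge d(u,v)$ for all $u,v\in X$, including $u=v$, then a tree satisfying \eqref{goal} can be constructed in $O(n^2)$ time.
\end{lemma}

\begin{proof}
The function $\mu_h$ is symmetric, and concatenation of walks gives $\mu_h(u,w)\ge\min\{\mu_h(u,v),\mu_h(v,w)\}$. In particular $\mu_h(u,v)\le\mu_h(u,u)\le 2h(u)$. For each $u$ take a copy of the half-line $(-\infty,h(u)]$ and place $u$ at its tip. For $u\ne v$, identify the two copies along $(-\infty,\mu_h(u,v)/2]$. By the inequalities above, these identifications are well defined and transitive. After discarding the common infinite ray, we obtain a tree $T$, the single-linkage dendrogram, with
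$$d_T(u,v)=h(u)+h(v)-\mu_h(u,v)\qquad(u\ne v).$$
Hence $d_T\ge d$. The walk consisting of a single link $xy$ shows that $d_T(x,y)\le U(xy)$.
\end{proof}

We will use the following observation twice.

\begin{lemma}\label{top}
Let $T$ be a tree containing $X$ and rooted at a point $t$. For every walk $W$ there are a link $xy$ of $W$ and a point $c\in P_T(x,y)$ which is an ancestor of all points of $W$. Moreover, $d_T(t,x)+d_T(t,y)=2d_T(t,c)+d_T(x,y)$.
\end{lemma}

\begin{proof}
The union of the paths $P_T(x,y)$, $xy\in W$, is connected. Let $c$ be its point closest to $t$, and choose a link whose path contains $c$.
\end{proof}

\subsection{Anchored systems}

Fix a function $g:X\to\mathbb R$, the {\em anchor}. For $f:X\to\mathbb R$ put
$$\Phi_U(f)(u)=\max_{v\in X}\big(d(u,v)-g(v)+\mu_{(f+g)/2}(u,v)\big).$$
We call $f$ a {\em solution for $(g,U)$} if $f\ge\Phi_U(f)$. Explicitly, with $h=(f+g)/2$, this means that for all $u,v$, every walk from $u$ to $v$ has a link $xy$ with
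\begin{equation}\label{sol}
d(u,v)+h(x)+h(y)-U(xy)\le f(u)+g(v).
\end{equation}
A solution remains a solution if $U$ is increased. Solving a one-sided monotone system and then averaging is an idea familiar from integer programs with two variables per inequality \cite{HMNT}.

\begin{center}
\fbox{\parbox{0.93\textwidth}{\small
{\bf Procedure} {\sc Raise}$(g,U,f_0,R,\eta)$\\
{\bf Input:} An anchor $g$, bounds $U$, a function $f_0$, and numbers $R,\eta>0$\\
{\bf Output:} A tree or the answer ``not''\\
1. Set $f:=f_0$.\\
2. {\bf While} some $u$ satisfies $f(u)<\Phi_U(f)(u)$ {\bf do}\\
3. \quad {\bf If} $f(u)\ge f_0(u)+R$ {\bf then return} ``not'', {\bf else} set $f(u):=f(u)+\eta$.\\
4. {\bf Return} the tree of Lemma \ref{heights} for $h=(f+g)/2$.}}
\end{center}

\begin{proposition}\label{raise}
{\sc Raise} runs in $O(n^3\lceil R/\eta\rceil)$ time, and any tree which it returns satisfies \eqref{goal}. If there is a solution $f^*$ for $(g,U-\eta)$ with $f_0\le f^*\le f_0+R$, then it returns a tree.
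\end{proposition}

\begin{proof}
Each value $f(u)$ is raised at most $\lceil R/\eta\rceil$ times, and each round takes $O(n^2)$ time. At line 4 we have $f(u)+g(v)-\mu_h(u,v)\ge d(u,v)$ for all $u,v$. Averaging this inequality with the one for $(v,u)$ gives the hypothesis of Lemma \ref{heights}.

Suppose that $f^*$ exists. We claim that $f\le f^*+\eta$ throughout. This holds initially. While it holds, the monotonicity of $\Phi_U$ gives
$$\Phi_U(f)\le\Phi_U(f^*+\eta)=\Phi_{U-\eta}(f^*)\le f^*.$$
Hence a point $u$ chosen in line 2 satisfies $f(u)<f^*(u)\le f_0(u)+R$. So ``not'' is not returned, and the claim survives the increase of $f(u)$.
\end{proof}

\section{Approximation algorithm for multiplicative distortion}

Let $G=(V,E)$ be a graph with metric $d$, and let the links be its edges. Choose any vertex $s$ and take the anchor $g(v)=d(s,v)$. The heights in an optimal tree may exceed $g$ by a factor $\lambda^*$. Nevertheless, they solve the anchored system.

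\begin{proposition}\label{key}
Let $T$ be a tree with $d\le d_T\le\lambda d$. Then $f(u)=d_T(s,u)$ is a solution for $(g,U)$ with $U\equiv 2\lambda-1$.
\end{proposition}

\begin{proof}
Root $T$ at $s$, extend $f$ to all points of $T$, and put $h=(f+g)/2$ on $V$. Given a walk from $u$ to $v$, let $xy$ and $c$ be as in Lemma \ref{top}. Since $d_T(x,y)\le\lambda$,
\begin{equation}\label{k1}
\tfrac12\big(f(x)+f(y)\big)\le f(c)+\lambda/2 .
\end{equation}
If $v=s$, then $c=s$. As $g\le f$, we get $h(x)+h(y)\le\lambda\le2\lambda-1$. Together with $d(u,s)\le f(u)$, this gives \eqref{sol}.

Let $v\neq s$, and consider a shortest $(s,v)$-path of $G$. The tree paths of its edges cover $P_T(s,v)$, which contains $c$. So it has an edge $zz'$ with $g(z')=g(z)+1$ and $c\in P_T(z,z')$. We have
$$g(x)\le g(z)+d(z,x)\le g(z)+d_T(z,c)+d_T(c,x),$$
and the same holds for $y$. Therefore
\begin{equation}\label{k2}
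\tfrac12\big(g(x)+g(y)\big)\le g(z)+d_T(z,c)+\lambda/2 .
\end{equation}
Finally, $c$ is an ancestor of $u$ and $d(z',v)=g(v)-g(z)-1$, so
\begin{equation}\label{k3}
d(u,v)\le d_T(u,z')+d(z',v)\le f(u)-f(c)+d_T(c,z')+g(v)-g(z)-1 .
\end{equation}
Adding \eqref{k1}, \eqref{k2}, \eqref{k3} and using $d_T(z,c)+d_T(c,z')=d_T(z,z')\le\lambda$, we obtain
$$d(u,v)+h(x)+h(y)\le f(u)+g(v)+2\lambda-1,$$
which is \eqref{sol}.
\end{proof}

This leads to the following algorithm and to our main theorem.

\begin{center}
\fbox{\parbox{0.93\textwidth}{\small
{\bf Algorithm} {\sc Anchored Tree}\\
{\bf Input:} A graph $G$ and a number $0<\eps\le1$\\
{\bf Output:} A non-contracting embedding of $G$ into a tree\\
1. Pick a vertex $s$, and set $g:=d(s,\cdot)$ and $\eta:=\eps/2$.\\
2. {\bf For} $\Lambda=1,\,1+\eta,\,1+2\eta,\ldots$ {\bf do}\\
3. \quad {\bf If} {\sc Raise}$(g,\Lambda,g,n^2,\eta)$ returns a tree, {\bf then return} this tree.}}
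\end{center}

\begin{theorem}\label{mult}
In $O(n^6/\eps^2)$ time, the algorithm {\sc Anchored Tree} embeds an unweighted graph into a tree with distortion at most $2\lambda^*-1+\eps$. With $\eps=1$, it is a polynomial factor $2$ approximation algorithm.
\end{theorem}

\begin{proof}
For an optimal tree, the function $f$ of Proposition \ref{key} satisfies $g\le f\le\lambda^*g\le n^2$. By Proposition \ref{raise}, line 3 succeeds whenever $\Lambda\ge2\lambda^*-1+\eta$. So the algorithm stops with $\Lambda\le2\lambda^*-1+2\eta$, after $O(n/\eps)$ calls of cost $O(n^5/\eps)$ each. By \eqref{goal}, the returned tree has distortion at most $\Lambda$.
\end{proof}

\section{Approximation algorithms for additive distortion}\label{additive}

\subsection{Accurate anchors}

Now $(X,d)$ is any finite metric space, and all pairs of distinct points are links.

\begin{theorem}\label{add}
Let $0<\eps\le 1$. One can embed $(X,d)$ into a tree
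\begin{itemize}
\item[(i)] with additive distortion at most $(2+\eps)\delta^*$ in time $O(n^3/\eps^2)$;
\item[(ii)] with additive distortion at most $(3/2+\eps)\delta^*$ in time $n^{O((\log n)/\eps)}$.
\end{itemize}
\end{theorem}

The proof rests on two propositions. Fix $\delta>0$ and a tree $T$ with $d\le d_T\le d+\delta$. For a point $t$ of $T$, write $h_t=d_T(t,\cdot)$. Call $g$ a {\em $\beta$-anchor} if $h_t\le g\le h_t+\beta$ on $X$ for some $t$. For example, $d(s,\cdot)+\delta$ is a $\delta$-anchor for every $s\in X$.

\begin{proposition}\label{anchor}
If $h_t\le g\le h_t+\beta$, then $h_t$ is a solution for $(g,d+\delta+\beta)$.
\end{proposition}

\begin{proof}
Root $T$ at $t$ and put $h=(h_t+g)/2\le h_t+\beta/2$. For a walk from $u$ to $v$, take $xy$ and $c$ from Lemma \ref{top}. Then
$$h(x)+h(y)-\big(d(x,y)+\delta+\beta\big)\le 2h_t(c)+d_T(x,y)-d(x,y)-\delta\le 2h_t(c).$$
Since $c$ is a common ancestor of $u$ and $v$, we also have $d(u,v)\le d_T(u,v)\le h_t(u)+g(v)-2h_t(c)$. The sum of these two inequalities is \eqref{sol}.
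\end{proof}

\begin{proposition}\label{list}
Given $d$, $\delta$, and $0<\eta\le1$, but not $T$, one can compute in time $n^{O((\log n)/\eta)}$ a list of functions which contains a $(1/2+3\eta)\delta$-anchor.
\end{proposition}

\subsection{Proof of Proposition \ref{list}}

Rescale so that $\delta=1$. We start with a variant of Yannakakis' protocol for separating a clique from a stable set \cite{Ya}.

\begin{lemma}\label{separate}
For a graph $\Gamma$ on $X$, one can compute in time $n^{O(\log n)}$ a family of subsets of $X$ with the following property. If $K$ is a clique and $A',B'$ are disjoint sets with no edge between them, then some member of the family contains $K$ and is disjoint from at least one of $A',B'$.
\end{lemma}

\begin{proof}
Count each vertex among its own neighbors. We maintain sets $Y$ and $Z$ with $K\subseteq Y\cup Z$ and $Y\cap B'=\emptyset$, starting from $Y=\emptyset$ and $Z=X$. If $Z=\emptyset$, then $Y$ is the required set. Otherwise, let $H$ consist of all vertices of $X$ adjacent to more than half of $Z$. If $K\subseteq H$ and $H\cap A'=\emptyset$, then $H$ is the required set. If not, one of the following steps is possible:
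\begin{itemize}
\item take $w\in K\setminus H$ and delete from $Z$ the non-neighbors of $w$;
\item take $w\in A'\cap H$ and move the neighbors of $w$ from $Z$ to $Y$.
\end{itemize}
Both steps preserve the invariants and at least halve $|Z|$. The effect of a step is determined by $w$ and the current $Y,Z$. So it suffices to list the sets $Y$ and $H$ produced by all sequences of at most $\log_2n+1$ vertices.
\end{proof}

Suppose that $X=A\cup B$ is a partition and that $t$ lies on $P_T(a,b)$ for all $a\in A$ and $b\in B$. Then
\begin{equation}\label{window}
\begin{aligned}
d(u,v)&\le h_t(u)+h_t(v)&&\text{for all }u,v\in X,\\
d(a,b)&\ge h_t(a)+h_t(b)-1&&\text{for }a\in A,\ b\in B .
\end{aligned}
\end{equation}
These inequalities allow us to improve a rough estimate of $h_t$ on one of the two sides.

\begin{lemma}\label{oneside}
Let $h_t-2\le\ell_0\le h_t$. From $d$, $\eta$, and $\ell_0$ alone, one can compute in time $n^{O((\log n)/\eta)}$ a list containing a function $\ell$ such that $\ell\le h_t$ on $X$, and $h_t-\ell\le1/2+\eta$ on all of $A$ or on all of $B$.
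\end{lemma}

\begin{proof}
Start with $\ell=\ell_0$. In each round, join distinct points $u,v$ in a graph $\Gamma$ if $d(u,v)<\ell(u)+\ell(v)+2\eta$. Let $K$ be the set where $h_t-\ell<\eta$. Let $A'$ and $B'$ be the subsets of $A$ and $B$ where $h_t-\ell>1/2+\eta$. By \eqref{window}, $K$ is a clique and no edge joins $A'$ to $B'$. Take the set $Y$ provided by Lemma \ref{separate} and increase $\ell$ by $\eta$ outside $Y$. Since $K\subseteq Y$, we still have $\ell\le h_t$. Moreover, $\ell$ has increased on all of $A'$ or on all of $B'$.

The sets $A'$ and $B'$ can only shrink. After $2\lceil2/\eta\rceil$ rounds, one of them has been raised entirely at least $\lceil2/\eta\rceil$ times. That set is now empty, because $h_t-\ell_0\le2$. To obtain the list, try every member of the family of Lemma \ref{separate} in every round.
\end{proof}

It remains to find a single point $t$ at which all sides are estimated well. Allowing edges of length zero, we may assume that $X$ is the set of leaves of $T$ and that all other nodes have degree 3. Subdivide each edge of length at most 2 into edges of length at most $\eta$, and leave the longer edges intact. Every node is then within distance 1 of an original node.

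Let $\mathcal N$ be the set of multiples of $\eta$ lying within distance 3 of one of the numbers $\frac12(d(a,b)+d(a,c)-d(b,c))$, where $a,b,c\in X$. It has $O(n^3/\eta)$ elements. The distance from $a\in X$ to an original node is an expression of this form with $d_T$ in place of $d$, and replacing $d_T$ by $d$ changes it by at most 1. Hence, for every node $t$, the number $\tau_t(a)$ obtained by rounding $h_t(a)$ up to a multiple of $\eta$ belongs to $\mathcal N$.

Apply Lemma \ref{oneside} to all functions
$$\ell_0(u)=\max\{d(u,a)-\tau,\ d(u,b)-\tau'\}\qquad(a,b\in X,\ \tau,\tau'\in\mathcal N).$$
For each function $\ell$ so obtained, put into a list $\mathcal L$ the following functions:
\begin{itemize}
\item[(a)] $\ell$ and $\ell-\eta$;
\item[(b)] the function equal to $\ell+\tau'-\tau-\eta$ on $S$ and to $0$ outside $S$, for all $\tau,\tau'\in\mathcal N$ and all sets $S=\{u:d(u,a)-d(u,b)\le\theta\}$ with $a,b\in X$ and $\theta\in\mathbb R$.
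\end{itemize}
There are $O(n^3)$ sets $S$, so $|\mathcal L|\le n^{O((\log n)/\eta)}$. Say that an edge $tt'$ of $T$ is {\em settled at $t$} if some $\ell\in\mathcal L$ satisfies $\ell\le h_t$ on $X$, and $h_t-\ell\le1/2+3\eta$ on the leaves lying on the side of $t'$.

\begin{lemma}\label{settled}
Every edge $tt'$ is settled at one of its ends.
\end{lemma}

\begin{proof}
Let $L$ be the length of the edge. Let $A$ and $B$ be the sets of leaves on the sides of $t$ and $t'$, and pick $a\in A$ and $b\in B$. By \eqref{window}, the function $\ell_0$ defined by $a,b,\tau_t(a),\tau_t(b)$ satisfies $h_t-1-\eta\le\ell_0\le h_t$. Let $\ell$ be given by Lemma \ref{oneside}. If $h_t-\ell\le1/2+\eta$ on $B$, then the edge is settled at $t$. So assume that this inequality holds on $A$. Note that $h_{t'}=h_t+L$ on $A$ and $h_{t'}=h_t-L$ on $B$. If $L\le\eta$, then $\ell-\eta$ settles the edge at $t'$.

Otherwise $L>2$. The difference $d(u,a)-d(u,b)$ is at most $h_t(a)-h_t(b)+1$ for $u\in A$. For $u\in B$ it is at least
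$$h_{t'}(a)-h_{t'}(b)-1=h_t(a)-h_t(b)+2L-1 .$$
Thus $A$ is one of the sets $S$ in (b). The number $\tau_{t'}(a)-\tau_t(a)-\eta$ lies in $[L-2\eta,L]$, so the corresponding function in (b) settles the edge at $t'$.
\end{proof}

Orient each edge towards an end at which it is settled. An oriented finite tree has a sink $t$. Let $\ell$ be the pointwise maximum of $0$ and of the at most three functions which settle the edges incident to $t$. Every leaf either lies beyond one of these edges or is $t$ itself. Hence $h_t-1/2-3\eta\le\ell\le h_t$ on $X$, and $\ell+1/2+3\eta$ is the required anchor. Trying all triples from $\mathcal L$ completes the proof of Proposition \ref{list}.\qed

\subsection{Proof of Theorem \ref{add}}

Let $e^*=\min_T\|d-d_T\|_\infty$. Lengthening all leaf edges by $e^*/2$ shows that $e^*\le\delta^*\le2e^*$. The algorithm of \cite{ABFPT} finds in $O(n^2)$ time a tree with $\ell_\infty$-error at most $3e^*$. This settles the case $\delta^*=0$. Otherwise it gives $O(1/\eta)$ candidates for $\delta$, one of which satisfies $\delta^*\le\delta\le(1+\eta)\delta^*$.

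For (i), take $\beta=\delta$ and $g=d(s,\cdot)+\delta$. For (ii), take $\beta=(1/2+3\eta)\delta$ and let $g$ range over the list of Proposition \ref{list}. For each candidate $\delta$ and each $g$, run
$$\text{\sc Raise}\big(g,\ d+\delta+\beta+\eta\delta,\ g-\beta,\ \beta,\ \eta\delta\big),$$
and output the best tree found. By Propositions \ref{raise} and \ref{anchor}, the correct choice gives additive distortion at most $\delta+\beta+\eta\delta$. It remains to take for $\eta$ a small constant multiple of $\eps$.\qed

\begin{corollary}\label{twosided}
The factors and running times of Theorem \ref{add} also hold for the problem of minimizing $\|d-d_T\|_\infty$.
\end{corollary}

\begin{proof}
Choose $\delta$ as above, but with $2e^*\le\delta\le(1+\eta)2e^*$, and put $d_0=d-\delta/2$ on pairs of distinct points. An optimal tree satisfies $d_0\le d_T\le d_0+\delta$. Propositions \ref{anchor} and \ref{list} did not use that $d$ is a metric, so they apply to $d_0$. Let $h_t\le g\le h_t+\beta$. Consider the system of Section \ref{prelim} with lower bounds $d_0-\beta/2$ on pairs of distinct points and with $U=d_0+\delta+\beta/2$.

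We claim that $h_t$ is a solution. For $u\ne v$, condition \eqref{sol} is the same as in Proposition \ref{anchor}. For $u=v$, it holds for the first link $ux$ of the walk, since $h(x)-h(u)\le d_T(u,x)+\beta/2\le U(ux)$. So {\sc Raise}, run with $U+\eta\delta$, returns a tree with error at most $(\delta+\beta)/2+\eta\delta$.
\end{proof}

\section{Hardness of approximation}

\begin{theorem}\label{hard}
For every fixed integer $k\ge1$, it is NP-hard to distinguish unweighted graphs with $\delta^*(G)\le4k$ from those with $\tl(G)\ge6k$. Consequently, for every $\eps>0$, it is NP-hard to approximate any of $\lambda^*(G)$, $\delta^*(G)$, $\tl(G)$ within a factor $3/2-\eps$.
\end{theorem}

The second assertion follows from the first by \eqref{chain}, on taking $k$ large. Since $e^*\le\delta^*\le 2e^*$ would lose a factor 2, we treat the $\ell_\infty$-error $e^*$ separately at the end of Subsection \ref{sat}. As in \cite{Lo}, the reduction passes through a chordal sandwich problem, in which some pairs must share a bag and others must not. The new point is to realize it in an unweighted graph while keeping the gap.

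\subsection{The construction}

Let $\varphi$ be a CNF formula with $m\ge 1$ nonempty clauses. We first build an auxiliary graph $\Sigma$ with $2m+2$ {\em terminals}. For each pair of terminals and each clause $C$, join the two terminals by a new path. Its inner nodes, called {\em occurrences}, correspond to the literals of $C$. Two nodes are {\em in conflict} if they are distinct terminals, or if they are occurrences of complementary literals on two paths with no common terminal. Adjacent nodes are never in conflict.

For $x\in\{0,1,\ldots,3k\}^{V(\Sigma)}$, let $\supp(x)=\{a:x_a>0\}$ and $\bg(x)=\{a:x_a>k\}$. Call $x$ {\em admissible} if $\supp(x)$ contains no conflict and $\bg(x)$ is empty, a single node, or a pair of adjacent nodes. Decreasing coordinates preserves admissibility. Write $\vee$ for the coordinatewise maximum.

The vertices of $G$ are the admissible vectors with $|\supp(x)|\le4$. Distinct vertices $x,y$ are adjacent if $\|x-y\|_\infty\le1$ and $x\vee y$ is admissible. For fixed $k$, this graph has polynomial size. Let $\kappa(x,y)$ be the maximum of $x_a+y_b$ over the conflicting pairs with $a\in\supp(x)$ and $b\in\supp(y)$, or 0 if there is no such pair.

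\begin{lemma}\label{distances}
The graph $G$ is connected and $\kappa(x,y)\le d(x,y)\le\max\{4k,\kappa(x,y)\}$.
\end{lemma}

\begin{proof}
Let $a\in\supp(x)$ and $b\in\supp(y)$ be in conflict. Along any edge of $G$, one of these two coordinates vanishes at both ends, so $z_a-z_b$ changes by at most 1. This quantity equals $x_a$ at $z=x$ and $-y_b$ at $z=y$. The lower bound follows.

For the upper bound, put $L=\max\{4k,\kappa(x,y)\}$ and
$$z^j=(x-j)^+\vee(y-L+j)^+\qquad(0\le j\le L),$$
where constants are added to every coordinate and $(\cdot)^+$ is the positive part. Then $z^0=x$, $z^L=y$, and $\|z^j-z^{j+1}\|_\infty\le1$. Consider
$$z^j\vee z^{j+1}=(x-j)^+\vee(y-L+j+1)^+ .$$
A conflict in its support would give conflicting $a,b$ with $x_a\ge j+1$ and $y_b\ge L-j$, contrary to $\kappa(x,y)\le L$. The first term can have a coordinate above $k$ only if $j<2k$, and the second only if $j\ge L-2k\ge2k$. Hence $z^j\vee z^{j+1}$ is admissible. Finally, $\supp(z^j)$ is contained in $\supp(x)$ for $j\le k$, in $\supp(y)$ for $j\ge L-k$, and in $\bg(x)\cup\bg(y)$ otherwise. So the $z^j$ are vertices of $G$, and consecutive ones are equal or adjacent.
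\end{proof}

\subsection{Unsatisfiable formulas}

\begin{lemma}\label{no}
If $\tl(G)<6k$, then $\varphi$ is satisfiable.
\end{lemma}

\begin{proof}
Take a tree-decomposition of length less than $6k$, with underlying tree $T$. For a node $a$ of $\Sigma$, the set $S_a=\{x:x_a=3k\}$ is nonempty and connected in $G$, because the other coordinates can be lowered to zero one unit at a time. Hence $T_a=\bigcup_{x\in S_a}T_x$ is a subtree. If $a$ and $b$ are adjacent, then $S_a\cap S_b\ne\emptyset$, so $T_a$ meets $T_b$. If they are in conflict, then $S_a$ and $S_b$ are at distance at least $6k$ by Lemma \ref{distances}, so $T_a\cap T_b=\emptyset$.

Mark one node of $T_p$ for each terminal $p$. Choose a node $t$ such that each component of $T-t$ contains at most $m+1$ marked nodes. At most one terminal subtree contains $t$. So we can choose $2m+1$ terminals whose subtrees lie in components of $T-t$, with at most $m+1$ in each component. List them component by component, and pair the $i$th with the $(i+m+1)$th for $1\le i\le m$. These pairs are disjoint, and the subtrees of each pair lie in different components.

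Consider the path of $\Sigma$ belonging to the $i$th pair and the $i$th clause. The subtrees of its nodes have a connected union, which must contain $t$. Hence $t\in T_{a_i}$ for some occurrence $a_i$ on this path. No two of $a_1,\ldots,a_m$ are in conflict, and their paths have no common terminals. Therefore no two of their literals are complementary, and making these literals true satisfies $\varphi$.
\end{proof}

\subsection{Satisfiable formulas}\label{sat}

\begin{lemma}\label{yes}
If $\varphi$ is satisfiable, then $\delta^*(G)\le4k$.
\end{lemma}

\begin{proof}
Fix a satisfying assignment, and obtain $\Sigma'$ by deleting from $\Sigma$ all occurrences of true literals. Every conflicting pair has a member in $\Sigma'$. For a component $Q$ of $\Sigma'$, let $\overline Q$ consist of $Q$ and its neighbors in $\Sigma$. Each path of the construction has lost a node. So $\overline Q$ consists either of occurrences on a single path, or of one terminal and of occurrences on paths ending at it. In both cases $\overline Q$ contains no conflict.

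Let $S$ be a star with one leg of length $2k$ for each component of $\Sigma'$. For a vertex $x$ of $G$ put
$$r(x)=\max_{a\in\Sigma'}(x_a-k)^+ .$$
If $r(x)=0$, let $\pi(x)$ be the center of $S$. If $r(x)>0$, then $\bg(x)$ meets exactly one component $Q(x)$ of $\Sigma'$, and $\bg(x)\subseteq\overline{Q(x)}$. In this case, let $\pi(x)$ be the point of the leg $Q(x)$ at distance $r(x)$ from the center.

For adjacent $x,y$ we have $|r(x)-r(y)|\le1$. If both values are positive, then $Q(x)=Q(y)$, because $x\vee y$ is admissible. Consequently $d_S(\pi(x),\pi(y))\le d(x,y)$ for all $x,y$. Attach each $x$ to $\pi(x)$ by an edge of length $2k$. The resulting tree $T$ satisfies
$$d_T(x,y)=d_S(\pi(x),\pi(y))+4k\le d(x,y)+4k\qquad(x\ne y).$$

By Lemma \ref{distances}, to prove $d\le d_T$ it suffices to show that $d_T(x,y)\ge x_a+y_b$ whenever $a,b$ are in conflict and $x_a+y_b>4k$. In this situation $a\in\bg(x)$ and $b\in\bg(y)$. By symmetry assume that $a\in\Sigma'$, so that $r(x)\ge x_a-k>0$. We cannot have both $r(y)>0$ and $Q(y)=Q(x)$, since then $a,b\in\overline{Q(x)}$. Thus
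$$d_T(x,y)=r(x)+r(y)+4k\ge x_a+3k\ge x_a+y_b .\qedhere$$
\end{proof}

Lemmas \ref{no} and \ref{yes} prove Theorem \ref{hard}. The same gap holds for the $\ell_\infty$-error. In the satisfiable case, pendant edges of length $k$ instead of $2k$ give $e^*\le2k$. In the unsatisfiable case, $2e^*\ge\delta^*\ge6k-1$. Together with Theorem \ref{add} and Corollary \ref{twosided}, this yields:

\begin{corollary}
Unless every problem in NP can be solved in quasi-polynomial time, the infimum of the factors achievable in quasi-polynomial time is exactly $3/2$, both for $\delta^*$ and for $\min_T\|d-d_T\|_\infty$.
\end{corollary}

\section{Final remarks}

For tree-length, distances from a root lead to the factor 2 by a direct greedy argument. Dourisboure and Gavoille \cite{DG} had proposed a greedy heuristic aiming at this factor. Below, $N(C)$ is the set of vertices outside $C$ with a neighbor in $C$.

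\begin{proposition}\label{treelength}
A tree-decomposition of length at most $2\,\tl(G)$ can be found in polynomial time.
\end{proposition}

\begin{proof}
Fix a vertex $s$, and try $k=1,2,\ldots$ in the following recursion, which starts with $C=V$. Among the vertices of $C$ within distance $2k$ of every vertex of $N(C)$, choose a vertex $y$ closest to $s$. Create the bag $N(C)\cup\{y\}$, and obtain its children by recursing on the components $C'$ of $G[C]-y$. Since $N(C')\subseteq N(C)\cup\{y\}$, this gives a tree-decomposition of length at most $2k$, provided that $y$ always exists.

Let $k=\tl(G)$, and root an optimal decomposition at a bag containing $s$. Let $X_C$ be the highest bag meeting $C$. We show by induction that every vertex of $N(C)$ is within distance $k$ of $X_C$. This is vacuous for $C=V$. If it holds for $C$, then any $y^*\in C\cap X_C$ is eligible. So $y$ exists and $d(s,y)\le d(s,y^*)$. A shortest $(s,y)$-path meets $X_C$ in a vertex $z$, and
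$$d(z,y)=d(s,y)-d(s,z)\le d(s,y^*)-d(s,z)\le d(z,y^*)\le k .$$
Thus every $x\in N(C')$ is within distance $k$ of $X_C$. Such a vertex $x$ lies in a bag at or below $X_{C'}$, and $X_{C'}$ is at or below $X_C$. Hence every path from $x$ to $X_C$ meets $X_{C'}$, which completes the induction.
\end{proof}

Two questions remain. The first is the exact threshold for multiplicative distortion, which lies in $[3/2,2]$ by Theorems \ref{mult} and \ref{hard}. Our proof of Proposition \ref{list} starts from a bounded additive estimate of the heights in an optimal tree, and we have no such estimate in the multiplicative setting. On the other hand, by Theorem \ref{add} and \eqref{chain}, distortion $(3/2+\eps)\delta^*+1$ is attainable in quasi-polynomial time. So the gap concerns graphs for which $\delta^*$ is substantially larger than $\lambda^*$. The second question is whether the factor $3/2+\eps$ for additive distortion can be reached in polynomial time.

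\begin{thebibliography}{99}

\bibitem{ABFPT} R. Agarwala, V. Bafna, M. Farach, M. Paterson, and M. Thorup, On the approximability of numerical taxonomy (fitting distances by tree metrics), {\it SIAM J. Comput.} 28 (1999), 1073--1085.

\bibitem{ADG} S. Albrechtsen, M. Distel, and A. Georgakopoulos, Excluding $K_{2,t}$ as a fat minor, arXiv:2510.14644.

\bibitem{BDHSZ} M. B\u{a}doiu, E. Demaine, M. Hajiaghayi, A. Sidiropoulos, and M. Zadimoghaddam, Ordinal embedding: approximation algorithms and dimensionality reduction, {\it APPROX-RANDOM} 2008.

\bibitem{BIS} M. B\u{a}doiu, P. Indyk, and A. Sidiropoulos, Approximation algorithms for embedding general metrics into trees, {\it SODA} 2007.

\bibitem{CV} D. Chakraborty and Y. Vax\`es, Additive quasi-isometry via rooted graph partitions and layering partition, arXiv:2609.36186.

\bibitem{CDNRV} V. Chepoi, F. F. Dragan, I. Newman, Y. Rabinovich, and Y. Vax\`es, Constant approximation algorithms for embedding graph metrics into trees and outerplanar graphs, {\it Discrete Comput. Geom.} 47 (2012), 187--214; arXiv:1007.0489.

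\bibitem{CF} V. Chepoi and B. Fichet, $\ell_\infty$-approximation via subdominants, {\it J. Math. Psych.} 44 (2000), 600--616.

\bibitem{DG} Y. Dourisboure and C. Gavoille, Tree-decompositions with bags of small diameter, {\it Discrete Math.} 307 (2007), 2008--2029.

\bibitem{Dr} F. F. Dragan, Graph parameters that are coarsely equivalent to tree-length, arXiv:2502.00951.

\bibitem{FKW} M. Farach, S. Kannan, and T. Warnow, A robust model for finding optimal evolutionary trees, {\it Algorithmica} 13 (1995), 155--179.

\bibitem{HMNT} D. S. Hochbaum, N. Megiddo, J. Naor, and A. Tamir, Tight bounds and 2-approximation algorithms for integer programs with two variables per inequality, {\it Math. Programming} 62 (1993), 69--83.

\bibitem{Lo} D. Lokshtanov, On the complexity of computing treelength, {\it Discrete Appl. Math.} 158 (2010), 820--827.

\bibitem{Ya} M. Yannakakis, Expressing combinatorial optimization problems by linear programs, {\it J. Comput. System Sci.} 43 (1991), 441--466.

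\end{thebibliography}

\end{document}
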